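\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Nonzero stiffness, sound modes and a sharp Luttinger bound
for odd--leg Heisenberg ladders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Antiferromagnetic Heisenberg ladders with an odd number of legs and
half--odd--integer spin are shown to have nonzero spin stiffness and
linearly dispersing spin excitations, for all positive leg and rung
couplings. The velocities obey a bound independent of the width. The
Luttinger parameter, defined by the slope of the static structure factor,
exists and is at least $1/2$, which is its value in the spin--$1/2$ chain.
The magnetization is of the order of a weak applied field, and the thermal
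free energy is at least of order $T^2$.
\end{abstract}

\maketitle

Whether a one--dimensional antiferromagnet has a gap depends on the spin in
its unit cell. This was predicted for chains by Haldane~\cite{haldane}, and
a computer--assisted proof of the spin--$1$ gap has recently
appeared~\cite{openai}. Ladders show the same distinction~\cite{dr}. The
susceptibility of the two--leg compound SrCu$_2$O$_3$ is activated, while
that of the three--leg compound Sr$_2$Cu$_3$O$_5$ stays finite at low
temperature~\cite{azuma}. Field theory~\cite{ah} describes an odd ladder by
the level--one Wess--Zumino--Witten model: a liquid with linear dispersion,
nonzero spin stiffness and Luttinger parameter $K=1/2$.

The published theorems say much less. Rojo~\cite{rojo} used the twist of
Lieb, Schultz and Mattis (LSM)~\cite{lsm,al} to show that a ladder of length
$N$ and odd width $W$ has one excited state of energy $O(W/N)$; see also
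Ref.~\cite{affleck}. Later work gives $O(\log N/N)$ in higher
dimensions~\cite{hastings}, and excludes a unique gapped ground state
directly in infinite volume~\cite{tasaki}. These statements, and the related
alternative between slow decay of correlations and broken translation
symmetry~\cite{an}, all allow a dimerized insulator. They give no lower
bound on the stiffness, the structure factor or the susceptibility.
Luttinger liquid behavior has been proved for nonintegrable chains close to
the free fermion point~\cite{bm}, but that method does not reach isotropic
exchange.

Here we prove that the stiffness of every odd ladder is positive, that it is
carried by sound modes, and that $K\ge1/2$. Neither a small parameter nor
integrability is needed.

The model is
\begin{equation}
H_N=J\sum_{x=1}^N\sum_{m=1}^{W}{\bf S}_{x,m}\cdot{\bf S}_{x+1,m}
+J'\sum_{x=1}^N\sum_{m=1}^{W-1}{\bf S}_{x,m}\cdot{\bf S}_{x,m+1},
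\end{equation}
with $J,J'>0$, $W$ odd and spin $S=\frac12,\frac32,\dots$. The chain $W=1$ is
included. The legs are periodic with $N$ even, and the rungs are open, so the
lattice is bipartite. The ground state $\psi_N$ is then a unique
singlet~\cite{lm}. Call its energy $E_N$ and the gap above it $\Delta_N$.

Let $\langle\cdot\rangle$ be the limit of these states along any subsequence
on which all local expectations converge; $N\to\infty$ always refers to this
subsequence. The limit is invariant under translations, reflection and spin
rotations. It is represented by a vector $\Omega$, with a Hamiltonian $H\ge0$
and $H\Omega=0$. Write ${\bf Q}_x=\sum_m{\bf S}_{x,m}$, $Q_x=Q^z_x$ and
$Q(f)=\sum_xf_xQ_x$. The dynamic structure factor is defined by
\begin{equation}
\langle Q(f)\Omega,g(H)Q(f)\Omega\rangle
=\int_{-\pi}^{\pi}\frac{dq}{2\pi}\,|\hat f(q)|^2\int g(E)\,\cS(q,dE),
\label{def}
\end{equation}
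and its total mass $\cS(q)$ is the static structure factor. We shall see that
it has a version continuous on $0<|q|<\pi$. The stiffness, or Drude weight,
$D$ is the coefficient of $\pi\delta(E)$ in the real part of the Kubo spin
conductivity.

\medskip
\noindent{\bf Theorem.} {\it There is a velocity $v_*$, depending on $S,J,J'$
but not on $W$, such that the following hold.

(i) There is a finite positive measure $\kappa$ on $(0,v_*]$ such that, for
every bounded continuous $g$,
\begin{equation}
\lim_{q\to0}\frac{2\pi}{|q|}\int g(E/|q|)\,\cS(q,dE)=\int g(v)\,\kappa(dv).
\end{equation}

(ii) The stiffness is $D=\pi^{-1}\int v\,\kappa(dv)$, and $D\ge J/(\pi^2W)$.

(iii) The total mass $K$ of $\kappa$ is at least $1/2$. That is,
\begin{equation}
\lim_{q\to0}\frac{\cS(q)}{|q|}=\frac{K}{2\pi}\ge\frac1{4\pi}.
\label{main}
\end{equation}

(iv) Let $e(h)$ be the ground state energy per rung in a uniform field $h$,
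and $\cF(T)$ the free energy per rung in zero field, both for $N=\infty$.
There is $c=c(S,W,J,J')>0$ such that, for small $h$ and $T$,}
\begin{equation}
ch^2\le e(0)-e(h)\le\frac{Wh^2}{8J},\qquad \cF(0)-\cF(T)\ge cT^2 .
\label{thermo}
\end{equation}

The constant in (\ref{main}) depends on no parameter of the model, and it is
the Bethe ansatz value for $W=1$, $S=\frac12$. By Fourier transformation,
the variance of $Q_1+\dots+Q_\ell$ is asymptotic to $(K/\pi^2)\ln\ell$.
Part (i) gives triplet excitations of wave vector $q$ and energy at most
$(v_*+o(1))|q|$, whereas the LSM estimate at $q=2\pi/N$ is proportional to
$Wq$. Since $e$ is concave, (\ref{thermo}) puts the magnetization between two
positive multiples of $h$.

The proof has six steps. The first two collect what we need from reflection
positivity and the Lee--Yang theorem. Step 3 derives (i) from causality.
Step 4 improves the LSM trial state until its energy is governed by $D$,
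which gives (ii). In Step 5 we show that a twisted state has odd total spin
with probability $1/2$, which gives (iii). Step 6 deduces (iv).

Throughout, $\hat q=2\sin(q/2)$, $\sinc u=\sin u/u$ and
$\nabla f_x=f_{x+1}-f_x$. Constants $c,C$ may depend on the model. For a
function $a$ on the line we put $a_L(x)=a(x/L)$ and
\[
\|a\|_*^2=\frac1{4\pi^2}\int|k|\,|\hat a(k)|^2\,dk .
\]
If $a\in C_c^\infty$, the lattice transform $L^{-1}\widehat{a_L}(k/L)$ tends
to $\hat a(k)$, and on $|k|\le\pi L$ it is bounded by $C_n(1+|k|)^{-n}$ for
every $n$.

We also need {\it soft cutoffs}. These are real $a\in C_c^\infty$, equal to
$1$ on a prescribed interval, with $\|a\|_*$ as small as we like. To get one,
average $n$ dilates of a fixed cutoff on widely separated scales. The norm
$\|\cdot\|_*$ is dilation invariant and the dilates are nearly orthogonal, so
the average has norm $O(n^{-1/2})$.

\medskip
{\em Step 1.} Define the current and the transverse bond energy by
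\[
j_x=\frac{iJ}2\sum_m(S^+_{x,m}S^-_{x+1,m}-{\rm h.c.}),\qquad
t_x=-\frac J2\sum_m(S^+_{x,m}S^-_{x+1,m}+{\rm h.c.}),
\]
and let $t=\langle t_x\rangle$. Rotation invariance gives
$\langle j_x\rangle=0$. The twist $U_f=e^{iQ(f)}$ satisfies
\begin{equation}
U_f^{-1}HU_f-H=\sum_x\big[\sin(\nabla f_x)\,j_x+(1-\cos\nabla f_x)\,t_x\big],
\label{twist}
\end{equation}
and the same holds for $H_N$. The first order in $f$ is the continuity
equation $i[H,Q_x]=j_{x-1}-j_x$.

For real $b$ put $\bar b_x=(b_{x-1}+2b_x+b_{x+1})/4$. We use the Gaussian
domination inequality of Dyson, Lieb and Simon and of Kennedy, Lieb and
Shastry~\cite{kls}, in the form
\begin{equation}
H_N-E_N\ge Q(\bar b)-\frac W{8J}\sum_xb_x^2 .
\label{gd}
\end{equation}
To match their setting, write each leg term $JS^z_{x,m}S^z_{x+1,m}$ as
$\frac J2(S^z_{x,m}+S^z_{x+1,m})^2$ minus one--site terms. Inside the squares
replace $S^z_{x,m}$ by $S^z_{x,m}-b_x/4J$. Their inequality says that this
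shift cannot lower the ground state energy. Expanding the squares, and using
$\sum(b_x+b_{x+1})^2\le4\sum b_x^2$, gives (\ref{gd}). Since only leg bonds
are shifted, their proof needs only reflections in planes that cut the legs.
It therefore applies for all $W$ and $J'$: after every second rung is rotated
by $\pi$ about the $y$ axis, the rung terms are unchanged and real, and the
leg couplings are ferromagnetic in the real matrices $S^x,iS^y,S^z$.

Taking $b$ constant in (\ref{gd}) gives the upper bound in (\ref{thermo}).
With $b=4J/WN$ it gives
\begin{equation}
H_N-E_N\ge\frac{2J}{WN}\qquad\text{on states with }S^z_{\rm Tot}=1 .
\label{sector}
\end{equation}
Second order perturbation theory in (\ref{gd}) bounds the expectation of
$(H_N-E_N)^{-1}$ in $Q(\bar b)\psi_N$ by $(W/8J)\sum b_x^2$. This survives the
limit, because the spectral measures converge weakly and $1/E$ is lower
semicontinuous on $[0,\infty)$. Hence, on $|q|<\pi$, the joint spectral measure
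of momentum and energy for $Q_0\Omega$ has a density in $q$, as in (\ref{def}).
For almost every $q$,
\begin{equation}
\int\frac{\cS(q,dE)}E\le\frac{W}{8J\cos^4(q/2)},\qquad
\int E\,\cS(q,dE)=\frac{t\hat q^2}2 ,
\label{ir}
\end{equation}
where the second relation is the second order of (\ref{twist}). The Schwarz
inequality gives $\cS(q)\le C|q|$ for $|q|\le\pi/2$. Therefore
\begin{equation}
\limsup_{L\to\infty}\|Q(a_L)\Omega\|\le C\|a\|_*\qquad(a\in C_c^\infty).
\label{soft}
\end{equation}

\medskip
{\em Step 2.} We next establish two auxiliary facts:
\begin{equation}
\Delta_N\ge\frac{2J}{WN},\qquad
\lim_{n\to\infty}\langle A\,B_n\rangle=\langle A\rangle\langle B\rangle ,
\label{aux}
\end{equation}
where $A,B$ are local and $B_n$ is $B$ translated by $n$ rungs. The tool is
the Lee--Yang theorem of Asano and of Suzuki and Fisher~\cite{sf}, in the
operator form of Ref.~\cite{wong}. It was recently used to bound gaps in a
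field~\cite{field}. We combine it in zero field with the Rayleigh inequality
for stable polynomials~\cite{branden}. The outcome resembles Simon's control
of the mass gap by the two--point function~\cite{simon}. We include the short
proofs of both tools in order to fix the signs.

Write each spin as a sum of $2S$ spins $\frac12$, and add
$-\lambda\sum{\bf S}_{x,m}^2$ to $H_N$. This term commutes with $H_N$. For
large $\lambda$ it leaves the two lowest levels unchanged, up to a common
shift. Let $\epsilon_k=\pm1$ be the sublattice of the $k$th spin $\frac12$.
All couplings are antiferromagnetic between the sublattices and ferromagnetic
within them.

To an operator $O$ attach the polynomial
$\sum\langle\mu|O|\mu'\rangle\prod_kz_k^{\mu_k}w_k^{\mu'_k}$, where
$\mu_k,\mu'_k\in\{0,1\}$ label the $S^z$ basis. Call $O$ {\it stable} if the
polynomial is identically zero, or has no zero in the region
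$\epsilon_k\im z_k>0>\epsilon_k\im w_k$. By Hurwitz's theorem, limits of
stable operators are stable.

Products and partial traces also preserve stability. Both are built from the
contraction $p=p_0+p_1z+p_2w+p_3zw\mapsto p_0+p_3$, where $z$ and $w$ range
over opposite half planes. Put $z=-w=\pm i(1-\zeta)/(1+\zeta)$. Then
$(1+\zeta)^2p=A_0+A_1\zeta+A_2\zeta^2$ has no zero in $|\zeta|<1$, so
$A_0\ne0$ and $|A_2|\le|A_0|$. Thus $A_0+rA_2\neq0$ for $0<r<1$, and its limit
$A_0+A_2=2(p_0+p_3)$ is stable.

The Boltzmann factor of one bond is proportional to $1+cP$ with $c>0$. Here
$P$ is twice the singlet projector for an antiferromagnetic bond, and the
transposition for a ferromagnetic one. The polynomials are
$(1+z_kw_k)(1+z_lw_l)$ plus, respectively,
\[
c(z_k-z_l)(w_k-w_l)\qquad\text{or}\qquad c(1+z_kw_l)(1+z_lw_k).
\]
In the variables $z$ and $-1/w$, each is a nonzero multiple of
$(\alpha-\alpha')(\beta-\beta')+c(\alpha-\beta')(\beta-\alpha')$, with
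$\alpha,\beta$ in the upper and $\alpha',\beta'$ in the lower half plane. This
cannot vanish, because $\zeta\mapsto(\zeta-\alpha')/(\zeta-\beta')$ maps the
upper half plane onto a convex set that omits $0$. By the Trotter formula
$e^{-\beta H_N}$ is stable. So are the ground state projector and the reduced
density matrices of $\langle\cdot\rangle$.

Now let $O$ be real and stable, and give real values to all but two variables
$z,z'$. The polynomial $p_0+p_1z+p_2z'+p_3zz'$ vanishes at a point with
$\im z'=-(p_1p_2-p_0p_3)\im z/|p_2+p_3z|^2$. The sign of $p_1p_2-p_0p_3$ is
therefore dictated by the half planes of $z$ and $z'$. Pass to angles by
setting
\[
p(\theta,\theta')=\langle\theta|O|\theta'\rangle,\qquad
|\theta\rangle=\bigotimes_k(\cos\theta_k|0\rangle+\sin\theta_k|1\rangle).
\]
We conclude that, for any two distinct variables $u,u'$ among the angles,
\begin{equation}
R=\partial_up\,\partial_{u'}p-p\,\partial_u\partial_{u'}p
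\quad\text{is everywhere $\ge0$ or everywhere $\le0$},
\label{ray}
\end{equation}
with a sign independent of $O$. In particular, $R$ vanishes identically if its
integral over all angles does. Such integrals are easy to evaluate. The
functions $\langle\theta|\mu\rangle$ are orthogonal with equal norms, and
$\partial/\partial\theta_k$ acts as $i\sigma^y_k$.

For the gap, put $\phi_0=\psi_N$ and let $\phi_1,\dots,\phi_r$ be a real
orthonormal basis of the first excited level, all viewed as functions of
$\theta$. Apply (\ref{ray}) to $e^{-\beta(H_N-E_N)}$ and the pair
$\theta_k,\theta'_k$. As $\beta\to\infty$,
\[
-e^{\beta\Delta_N}R\to\sum_{n=1}^r\omega_n(\theta)\omega_n(\theta'),\qquad
\omega_n=\phi_0\,\partial_k\phi_n-\phi_n\,\partial_k\phi_0 .
\]
The limit has one sign, and its integral is proportional to
$\sum_n|\langle\phi_0,\sigma^y_k\phi_n\rangle|^2$. If every $\phi_n$ were a
singlet, the integral would vanish. Setting $\theta'=\theta$ would then give
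$\omega_n\equiv0$ for every $k$, so $\phi_n\propto\phi_0$, which is absurd.
The level therefore contains a state with $S^z_{\rm Tot}=1$, and
(\ref{sector}) gives the first part of (\ref{aux}).

For the second part, fix a finite set $X$ of rungs. Let $\rho$ be any limit
point of the density matrices on $X\cup(X+n)$, as $n\to\infty$ with fixed
parity. It is real and stable. Let $a$ be a soft cutoff equal to $1$ near the
origin, and take first $L$ and then $n$ large. The unitary $e^{i\pi Q(a_L)}$
rotates $X$ by $\pi$ and does not act on $X+n$. By (\ref{soft}) it moves
$\Omega$ arbitrarily little. Hence $\rho$ is invariant under this rotation of
the first block alone.

Take $u$ in the first block and $u'$ in the second. Then $\partial_up$
represents an operator that is odd under the rotation, and $\partial_{u'}p$
one that is even. It follows that
$\int R=2\int\partial_up\,\partial_{u'}p=0$. So
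$\partial_u\partial_{u'}\ln|p|=0$ for all such pairs, wherever $p\ne0$. Since
$p$ is analytic, it factorizes between the blocks. Thus $\rho$ is a product,
and (\ref{aux}) is proved.

One consequence is that the translation operator has no eigenvector
orthogonal to $\Omega$. The lines $q=0$ and $q=\pi$ therefore carry no
spectral weight of $Q_0\Omega$ or of $j_0\Omega$.

\medskip
{\em Step 3.} Let $\sigma_q$ be the even measure on the real line that equals
$E\,\cS(q,dE)/\hat q^2$ for $E\ge0$. By (\ref{ir}) its mass is $t$. By the
continuity equation, the spectral measure of $j_0\Omega$ is
$E\,\sigma_q(dE)\,dq/2\pi$ on $E>0$. With $j_x(s)=e^{isH}j_xe^{-isH}$, we get
for almost every $q$
\begin{align}
\gamma(q,s)&\equiv\sum_xe^{-iqx}\,i\langle[j_x(s),j_0]\rangle
=\int E\sin(Es)\,\sigma_q(dE),\nonumber\\
\Phi(q,s)&\equiv t-\int_0^s\gamma(q,u)\,du=\int\cos(Es)\,\sigma_q(dE).
\label{kubo}
\end{align}
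The Lieb--Robinson bound~\cite{lr} reads
$\|[j_x(s),j_0]\|\le Ce^{v_0|s|-|x|}$, and it holds likewise for other local
operators. The velocity $v_0$ depends only on the total strength of the bonds
at one site, so it is independent of $W$. We set $v_*=2v_0$.

The function $\Phi$ is thus continuous, and smooth in $s$. By L\'evy's theorem
$\sigma_q$ extends to a weakly continuous family for which (\ref{kubo}) holds
at every $q$. The bound in (\ref{ir}) extends by lower semicontinuity. This
gives the continuous version of $\cS$. The Kubo conductivity at frequency $ip$
is
\[
Z(q,p)=\int_0^\infty e^{-ps}\Phi(q,s)\,ds=\int\frac{\sigma_q(dE)}{p-iE}
\qquad(\re p>0),
\]
so that $\re Z\ge0$ and $D=\sigma_0(\{0\})$.

It is known that the Lieb--Robinson bound makes response functions analytic in
$q$ and limits the speed of sound~\cite{delacretaz}. We now show that, together
with positivity, it forces a scaling limit to exist. Write
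$\Phi(q,s)=\sum_xe^{-iqx}\varphi(x,s)$. Then $|\varphi|\le t$, and
$M=\sum_x\int_0^{|x|/v_*}|\varphi|\,ds$ is finite. The function
\[
Z_+(q,p)=M+\sum_x\int_{|x|/v_*}^\infty e^{-iqx-ps}\varphi(x,s)\,ds
\]
is holomorphic in the tube $\re p>v_*|\im q|$. For real $q$ it satisfies
$|Z_+-Z|\le2M$ and $\re Z_+\ge0$. In fact $\re Z_+\ge0$ in the whole tube.
Indeed,
\[
\lambda\mapsto Z_+\big(\re q+\lambda\im q,\;p-v_*|\im q|(1+i\lambda)\big)
\]
is bounded and holomorphic in the upper half plane, has nonnegative real part
on the real axis, and equals $Z_+(q,p)$ at $\lambda=i$.

Consider the functions $\varepsilon Z_+(\varepsilon q,\varepsilon p)$ for
$0<\varepsilon\le1$. They have nonnegative real part and are bounded at
$(0,1)$, so they form a normal family. If $q$ is imaginary and $p>v_*|q|$, then
$Z_+(\varepsilon q,\varepsilon p)$ is holomorphic with nonnegative real part
on the half plane $\re\varepsilon>0$. The Herglotz representation then shows
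that $\varepsilon Z_+(\varepsilon q,\varepsilon p)$ converges as
$\varepsilon\downarrow0$. These points $(q,p)$ form a set of uniqueness. By
Vitali's theorem the family converges in the whole tube to a holomorphic
function $Z_0$, homogeneous of degree $-1$.

For $q>0$, let $\nu_q$ be the image of $\sigma_q$ under $E\mapsto v=E/q$. Its
Stieltjes transform is $qZ(q,qp)$, which converges as $q\to0$. Hence $\nu_q$
converges vaguely to an even measure $\nu$, with
\[
\int\frac{\nu(dv)}{p-iv}=Z_0(1,p)=\frac1p\,Z_0(1/p,1)\qquad(p>0).
\]
Letting $p\to\infty$ shows that $\nu$ has mass $Z_0(0,1)=D$. The function
$Z_0(\cdot,1)$ is holomorphic in the disk of radius $1/v_*$, and is real and
even on the real axis. So the right side continues to $|p|>v_*$, and there it
is imaginary for imaginary $p$. By Stieltjes inversion, $\nu$ is supported in
$[-v_*,v_*]$.

Finally,
\[
\frac{2\pi}{q}\int g(E/q)\,\cS(q,dE)
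=\frac{\pi\hat q^2}{q^2}\int\frac{g(|v|)}{|v|}\,\nu_q(dv).
\]
The integrand vanishes at infinity and $\nu_q$ has mass $t$. Near $v=0$ the
integrand is uniformly integrable, because (\ref{ir}) bounds
$\int v^{-2}d\nu_q$. This also gives $\nu(\{0\})=0$. Part (i) follows with
$\kappa(dv)=2\pi\nu(dv)/v$ on $v>0$, and $\int v\,d\kappa=\pi D$. In particular
(\ref{soft}) sharpens to
\begin{equation}
\lim_{L\to\infty}\|Q(a_L)\Omega\|^2=K\|a\|_*^2 .
\label{var}
\end{equation}
So far $\kappa$ could be zero.

\medskip
{\em Step 4.} We claim that
\begin{equation}
\limsup_{N\to\infty}N\Delta_N\le2\pi^2D .
\label{sharp}
\end{equation}
Together with (\ref{aux}) this proves (ii). The plain twist gives
(\ref{sharp}) with $t$ in place of $D$. A relation of this kind was obtained by
Oshikawa~\cite{oshikawa} from a flux insertion argument; our proof is
variational. The Bethe ansatz values for the spin--$\frac12$ chain, $D=J/4$ and
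$N\Delta_N\to\pi^2J/2$, give equality.

Let $A$ be a local self--adjoint operator that commutes with $S^z_{\rm Tot}$,
and let $\cA=\sum_xA_x$ be the sum of its translates. Put $q=2\pi/N$ and
\[
\Psi=\exp\Big(iq\sum_xxQ_x\Big)\,e^{iq\cA}\,\psi_N .
\]
The factor $e^{iq\cA}$ preserves both the momentum and $S^z_{\rm Tot}=0$. On
this subspace, a translation multiplies the first factor by
$e^{2\pi iQ_1}=-1$, exactly as in Ref.~\cite{rojo}. So $\Psi$ is orthogonal to
$\psi_N$. This is the only place where the parity of $2WS$ matters.

Expand the energy of $\Psi$ in $q$, using (\ref{twist}). The first order terms
have zero expectation. The remainder after second order is $O(Nq^3)$, since it
consists of commutators of sums of local operators. Hence
$N\Delta_N\le2\pi^2D[A]+o(1)$, where
\[
D[A]=t+\sum_x\big\langle\,2i[j_x,A]+[A_x,[H,A]]\,\big\rangle .
\]

Call an operator {\it localized} if it is a sum of terms that commute with
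$S^z_{\rm Tot}$, the $r$th being supported within distance $r$ of the origin
and exponentially small in $r$. By truncation, the bound
$\limsup N\Delta_N\le2\pi^2D[A]$ extends to localized self--adjoint $A$. By the
Lieb--Robinson bound, $j_0(s)$ is localized, uniformly for bounded $s$. Choose
\[
A=\int w(s)j_0(s)\,ds,\qquad
w(s)=\tfrac12\,{\rm sgn}(s)\max(1-|s|/\tau,0),
\]
and note that $\eta(E)\equiv E\int w(s)\sin(Es)\,ds=1-\sinc E\tau$. From
(\ref{kubo}),
\begin{align*}
\sum_x\langle i[j_x,A]\rangle&=\int w(s)\gamma(0,-s)\,ds=-\int\eta\,d\sigma_0,\\
\sum_x\langle[A_x,[H,A]]\rangle
&=\iint w(s)w(s')\,\partial_s\gamma(0,s-s')\,ds\,ds'=\int\eta^2\,d\sigma_0 .
\end{align*}
Therefore $D[A]=D_\tau\equiv\int\sinc^2(E\tau)\,\sigma_0(dE)$. This tends to
$D$ as $\tau\to\infty$, and (\ref{sharp}) follows.

\medskip
{\em Step 5.} Let $f$ be a smooth real function, equal to $0$ far to the left
and to $2\pi$ far to the right. The double twist $V=e^{2iQ(f_L)}$ is a local
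unitary, because $e^{4\pi iQ_x}=1$. We first show that $D>0$ implies
\begin{equation}
\lim_{L\to\infty}\langle V\rangle=0 .
\label{resta}
\end{equation}
The vanishing of such expectations was proposed as the mark of a conductor by
Resta and Sorella~\cite{resta}. Here it holds because $V$ shifts the current by
an amount that the ground state fluctuations cannot hide.

Let $a$ be a soft cutoff equal to $1$ on the support of $f'$. For fixed $\tau$
put
\[
\tilde\jmath_x=\frac1{2\tau}\int_{-\tau}^{\tau}j_x(s)\,ds,\qquad
B=\sum_xa(x/L)\,\tilde\jmath_x,\qquad
\Theta_x=i\Big[\tilde\jmath_x,\sum_y(y-x)Q_y\Big].
\]
The continuity equation and $i[j_0,\sum_yyQ_y]=t_0$ give
$\langle i[j_0(s),\sum_yyQ_y]\rangle=\Phi(0,s)$. Hence
$\langle\Theta_0\rangle=\int\sinc(E\tau)\,d\sigma_0$, which tends to $D$ as
$\tau\to\infty$.

Since $\tilde\jmath_0$ is localized, Taylor expansion of $f$ about $x/L$ gives
\[
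V^{-1}\tilde\jmath_xV-\tilde\jmath_x=\frac2Lf'(x/L)\,\Theta_x+O(L^{-2})
\]
in norm, uniformly in $x$. (A term of range $r$ contributes an error
$O(r^4/L^2)$ times its norm.) Sum over the $O(L)$ rungs in $B$. By the
clustering in (\ref{aux}), the spatial average of the $\Theta_x$ has vanishing
variance, so $(V^{-1}BV-B)\Omega\to4\pi\langle\Theta_0\rangle\Omega$ in norm.
Thus
\begin{equation}
\langle[B,V]\rangle=4\pi\langle\Theta_0\rangle\langle V\rangle+o(1).
\label{comm}
\end{equation}

On the other hand, (\ref{twist}) shows that $V^{\pm1}\Omega$ has energy at most
$2t\|f'\|_2^2/L$. By the Schwarz inequality,
\begin{equation}
|\langle[B,V]\rangle|\le2\,(1+2t\|f'\|_2^2)^{1/2}\,\|(1+LH)^{-1/2}B\Omega\| .
\label{cs}
\end{equation}
The square of the last norm is
\[
\frac1{4\pi}\int_{-\pi L}^{\pi L}dk\,
\Big|\frac{\widehat{a_L}(k/L)}L\Big|^2
\int\sinc^2(E\tau)\Big(1-\frac1{1+L|E|}\Big)\sigma_{k/L}(dE).
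\]
Note that $(1-\sinc^2E\tau)/(1+L|E|)\to0$ uniformly in $E$. By Step 3, for
$k\neq0$ the inner integral tends to
\[
D_\tau-\int\frac{\nu(dv)}{1+|kv|}\le D_\tau-D+Dv_*|k| .
\]
Here it is essential that the sound modes carry the whole Drude weight.
Dominated convergence, (\ref{comm}) and (\ref{cs}) now give
\[
\langle\Theta_0\rangle^2\limsup_{L\to\infty}|\langle V\rangle|^2
\le C_f\big[(D_\tau-D)\|a\|_2^2+Dv_*\|a\|_*^2\big],
\]
with $C_f$ independent of $a$ and $\tau$. Let $\tau\to\infty$, and then
$\|a\|_*\to0$. Since $D>0$, this proves (\ref{resta}).

We now use the full rotation group. On a ring with $N\gg L$, let $U=U_{f_L}$,
so that $U^2=V$. The state $U\psi_N$ has $S^z_{\rm Tot}=0$. On its component of
total spin $\ell$, the rotation $e^{i\pi S^y_{\rm Tot}}$ acts as $(-1)^\ell$.
This rotation fixes $\psi_N$ and conjugates $U$ to $U^{-1}$. So the mean of
$(-1)^\ell$ is $\langle\psi_N,V^{-1}\psi_N\rangle$.

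Put $u=e^{-if}-1\in C_c^\infty$. Since $\psi_N$ is a singlet, the mean of
$\ell(\ell+1)$ is
\[
\|S^+_{\rm Tot}U\psi_N\|^2=\Big\|\sum_xu(x/L)\,Q_x^+\psi_N\Big\|^2
=2\|Q(u_L)\psi_N\|^2 .
\]
For integers $\ell\ge0$ we have $\ell(\ell+1)\ge1-(-1)^\ell$. Take the mean of
this inequality, let $N\to\infty$ and then $L\to\infty$, and use (\ref{var})
and (\ref{resta}). The result is
\begin{equation}
2K\,\|e^{-if}-1\|_*^2\ge1 .
\label{key}
\end{equation}

It remains to choose the profile. For $f(x)=\pi+2\arctan x$ we have
$u=2i/(x-i)$. Its transform has modulus $4\pi e^{-|k|}$ on one half line and
vanishes on the other, so $\|u\|_*=1$. This $f$ only approaches its limits like
$1/|x|$. However, cutting off its tails smoothly on a scale $r\to\infty$ gives
admissible profiles whose $u$ converge in the Sobolev space $H^1$, and hence in
$\|\cdot\|_*$. So (\ref{key}) gives $K\ge1/2$, which is (iii).

\medskip
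{\em Step 6.} To prove the lower bounds in (iv) we build trial states by
measuring the spin in blocks of length $L$. Fix a nonzero real
$a\in C_c^\infty(0,1)$ with $|a|\le\frac12$. For $0\le i<n=\lfloor N/L\rfloor$,
let $b^i_x=a(x/L-i)$ and $X_i=Q(\bar b^i)$. For large $L$ the $\bar b^i$ have
disjoint supports. The $X_i$ commute, and we regard them as random variables in
the state $\psi_N$, with expectation $\mathbb E$. The averaging $b\to\bar b$
does not affect the limit (\ref{var}). So (iii) gives $\mathbb EX_i^2\ge c$,
when first $L$ and then $N$ is large. No constant below depends on $L$ or $N$.

We also have
\begin{equation}
\mathbb E\,e^{\xi\cdot X}\le e^{C|\xi|^2}\qquad(\xi\in\mathbb R^n).
\label{subg}
\end{equation}
Suppose first that all $|\xi_i|\le L$, and write $\xi\cdot X=2Q(g)$. Let $\Psi$
be the normalized state proportional to $e^{Q(g)}\psi_N$. Both operators
$e^{\pm Q(g)}H_Ne^{\mp Q(g)}$ have expectation $E_N$ in $\Psi$. Averaging
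(\ref{twist}) over $f=\pm ig$ therefore gives
\[
\langle H_N-E_N\rangle_\Psi
=\sum_x(\cosh\nabla g_x-1)\langle t_x\rangle_\Psi\le C|\xi|^2/L .
\]
Then (\ref{gd}) with $b=\sum_i\xi_ib^i/L$ yields
$\langle\xi\cdot X\rangle_\Psi\le C|\xi|^2$. The left side equals
$\xi\cdot\nabla_\xi\ln\mathbb Ee^{\xi\cdot X}$, and integrating along a ray
gives (\ref{subg}). Components with $|\xi_i|>L$ are covered by the trivial
bound $|X_i|\le CL$.

Now apply to $\psi_N$ the measurement with operators
$\prod_i(2/\pi)^{1/4}e^{-(y_i-X_i)^2}$, $y\in\mathbb R^n$. Its outcome $Y$ is
$X$ plus independent Gaussian noise of variance $1/4$. Call the resulting pure
state $\psi_Y$, and its average over outcomes $\rho$. Equivalently, $\rho$ is
the mixture of the states $e^{i\xi\cdot X}\psi_N$ with $\xi$ standard normal.
By (\ref{twist}), its energy exceeds $E_N$ by at most $Cn/L$.

By Holevo's bound~\cite{holevo}, the entropy of $\rho$ is at least the mutual
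information $I$ of $X$ and $Y$. Apply the Gibbs variational inequality to the
law of $X$ given $Y$, and use (\ref{subg}). For a small fixed $\lambda>0$,
\[
I\ge\lambda\,\mathbb E\,X\cdot Y-C\lambda^2\,\mathbb E|Y|^2\ge cn .
\]
The variational principle for the free energy now gives
\begin{equation}
\cF(T)\le\cF(0)+C/L^2-cT/L .
\label{fT}
\end{equation}

For the field, follow the measurement by a rotation of each rung $x$ in block
$i$ about the $y$ axis, through the angle
$\alpha_x={\rm sgn}(Y_i)\arcsin\bar b^i_x$. Since $\psi_Y$ has
$S^z_{\rm Tot}=0$, the transverse components of the spin and of the current have
zero expectation in it. By (\ref{twist}), written for the $y$ axis, the rotation
costs at most $C\sum_x(\nabla\alpha_x)^2\le Cn/L$. With the proper sense of
rotation, it produces a mean total spin along the first spin axis equal to
\[
\sum_i\mathbb E\,X_i\,{\rm sgn}\,Y_i
=\sum_i\mathbb E\,|X_i|\,{\rm erf}(\sqrt2\,|X_i|)\ge cn .
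\]
The last inequality holds because $\mathbb EX_i^2\ge c$ and, by (\ref{subg}),
$\mathbb EX_i^4\le C$. The direction of the field is immaterial, so
\begin{equation}
e(h)\le e(0)+C/L^2-c|h|/L .
\label{eh}
\end{equation}
Choosing $L$ to be a large multiple of $1/T$ in (\ref{fT}), and of $1/|h|$ in
(\ref{eh}), proves (iv) and completes the theorem.

\medskip
The argument carries over to three related situations. (a) The rung may be any
connected bipartite graph with an odd number of sites and positive couplings.
The theorem is unchanged, with $v_*$ determined by the largest total bond
strength at one site. (b) If $WS$ is an integer, the orthogonality in Step 4 is
lost. Part (i) still holds, and Step 5 shows that either $K=0$ or $K\ge1/2$.
(c) If an odd rung is closed into a ring, the lattice is frustrated and Step 2
is lost. Suppose nevertheless that the $\psi_N$ are unique and that their limit
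clusters. The remaining steps then show that either $K\ge1/2$, or $K=0$ and
$N\Delta_N\to0$.

Part of the field theory prediction remains open. We have proved $K\ge1/2$ but
not $K=1/2$. We have not shown that $\kappa$ is concentrated at a single
velocity, or that it is the same for every subsequence. Our bounds hold for all
$J'>0$, while $W$ decoupled spin--$\frac12$ chains have $K=W/2$. A proof of the
reverse inequality must therefore use the relevance of the rung coupling at
long distances.

\begin{thebibliography}{99}

\bibitem{haldane} F. D. M. Haldane, Phys. Rev. Lett. {\bf 50}, 1153 (1983).

\bibitem{openai} OpenAI, {\it The periodic spin-one Haldane gap}, preprint
(September 2026); see also S. Lu, arXiv:2611.11049.

\bibitem{dr} E. Dagotto and T. M. Rice, Science {\bf 271}, 618 (1996).

\bibitem{azuma} M. Azuma, Z. Hiroi, M. Takano, K. Ishida, and Y. Kitaoka,
Phys. Rev. Lett. {\bf 73}, 3463 (1994).

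\bibitem{ah} I. Affleck and F. D. M. Haldane, Phys. Rev. B {\bf 36}, 5291
(1987); for ladders, G. Sierra, J. Phys. A {\bf 29}, 3299 (1996).

\bibitem{rojo} A. G. Rojo, Phys. Rev. B {\bf 53}, 9172 (1996);
arXiv:cond-mat/9512118.

\bibitem{lsm} E. Lieb, T. Schultz, and D. Mattis, Ann. Phys. (N.Y.) {\bf 16},
407 (1961).

\bibitem{al} I. Affleck and E. H. Lieb, Lett. Math. Phys. {\bf 12}, 57 (1986).

\bibitem{affleck} I. Affleck, Phys. Rev. B {\bf 37}, 5186 (1988).

\bibitem{hastings} M. B. Hastings, Phys. Rev. B {\bf 69}, 104431 (2004);
B. Nachtergaele and R. Sims, Commun. Math. Phys. {\bf 276}, 437 (2007).

\bibitem{tasaki} H. Tasaki, arXiv:1708.05186 and arXiv:2202.06243, extending
Ref.~\cite{al}.

\bibitem{an} M. Aizenman and B. Nachtergaele, Commun. Math. Phys. {\bf 164},
17 (1994); M. Aizenman, S. Goldstein, and J. L. Lebowitz, J. Stat. Phys.
{\bf 103}, 601 (2001).

\bibitem{bm} G. Benfatto and V. Mastropietro, J. Stat. Phys. {\bf 138}, 1084
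(2010); {\bf 143}, 251 (2011).

\bibitem{lm} E. Lieb and D. Mattis, J. Math. Phys. {\bf 3}, 749 (1962).

\bibitem{kls} F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. {\bf 18},
335 (1978); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys.
{\bf 53}, 1019 (1988).

\bibitem{sf} T. Asano, J. Phys. Soc. Jpn. {\bf 29}, 350 (1970); M. Suzuki and
M. E. Fisher, J. Math. Phys. {\bf 12}, 235 (1971).

\bibitem{wong} B. Wong, S. Bravyi, D. Gosset, and Y. Liu, arXiv:2602.03605.

\bibitem{field} C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi,
D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401.

\bibitem{branden} P. Br\"and\'en, Adv. Math. {\bf 216}, 302 (2007).

\bibitem{simon} B. Simon, Commun. Math. Phys. {\bf 31}, 127 (1973).

\bibitem{lr} E. H. Lieb and D. W. Robinson, Commun. Math. Phys. {\bf 28}, 251
(1972); B. Nachtergaele and R. Sims, arXiv:0712.3318.

\bibitem{delacretaz} See L. V. Delacr\'etaz, arXiv:2606.02391, and references
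therein.

\bibitem{oshikawa} M. Oshikawa, Phys. Rev. Lett. {\bf 90}, 236401 (2003).

\bibitem{resta} R. Resta and S. Sorella, Phys. Rev. Lett. {\bf 82}, 370
(1999); for powers of the twist, see M. Nakamura and J. Voit, Phys. Rev. B
{\bf 65}, 153110 (2002).

\bibitem{holevo} A. S. Holevo, Probl. Inf. Transm. {\bf 9}, 177 (1973).

\end{thebibliography}

\end{document}
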